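\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\core}{core}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
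\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Species of Green rings and the growth of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every dimension-bounded species of the Green ring of a finite group takes complex conjugate values on dual modules, so that the Banach completion of the Green ring is always symmetric. We deduce this from a theorem on algebraic groups: for every fixed $d$ and every fixed characteristic $p>0$, the dimensions of the indecomposable tilting modules of $\GL_d$ grow subexponentially with the highest weight. Consequently the indecomposable summands of the tensor powers of any modular representation grow subexponentially, and so do the decomposition numbers of symmetric groups for partitions with a bounded number of parts.
\end{abstract}

\maketitle

\section{Introduction}

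Let $G$ be a finite group and let $k$ be an algebraically closed field of characteristic $p>0$. Direct sums and tensor products of $kG$-modules are recorded by the Green ring $a(kG)$. Following Benson and Parker \cite{BP}, a ring homomorphism from $a(kG)$, or from one of its subrings or quotients, to $\IC$ is called a \emph{species}. The columns of the Brauer character table are species. So are the columns of the trivial source character table, which B\"ohmler, Farrell and Lassueur \cite{BFL} computed for families of groups $\SL_2(q)$. These species behave like ordinary characters: their values are sums of roots of unity, and dual modules have complex conjugate values. It is natural to ask how much of this survives for the whole Green ring, whose basis of indecomposable modules is usually unclassifiable.

Benson and Symonds \cite{BS} and Benson \cite{Ben} found the appropriate setting for this question. A species $s$ of $a(kG)$ is \emph{dimension-bounded} if $|s(M)|\leq\dim M$ for every module $M$. These are the species which extend to the completion $\hat a(kG)$ of $\IC\otimes_\IZ a(kG)$ in the norm $\sum a_M[M]\mapsto\sum|a_M|\dim M$, where $M$ runs over the indecomposable modules. Duality makes $\hat a(kG)$ a Banach $*$-algebra. It is called \emph{symmetric} if $s(M^*)=\overline{s(M)}$ for all $M$ and all dimension-bounded $s$. Whether this always holds is left open in \cite{BS,Ben}. The question matters because these species compute the growth rate $\gamma(M)$ of the non-projective part of $M^{\otimes n}$, and more generally the growth rate $\gamma_\fX(M)$ of the part lying outside any tensor ideal $\fX$.

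The obstacle is that a single indecomposable summand of $M^{\otimes n}$ might have dimension exponential in $n$. The universal case is that of the natural module of $\GL_d$, where the summands are the indecomposable tilting modules $T(\lambda)$. For $d=2$ Donkin's tensor product formula \cite{Don} gives polynomial growth. For $d\geq3$ that formula says nothing near the walls of the dominant cone, and the billiards conjecture of Lusztig and Williamson \cite{LW} for $\SL_3$ (see also \cite{Jen}) predicts exponential growth there. Coulembier, Ostrik and Tubbenhauer \cite{COT} showed that the number of indecomposable summands of $M^{\otimes n}$ has growth rate $\dim M$. This controls the average summand, but not the rare ones which survive modulo a tensor ideal. Meng \cite{Meng} recently showed that the dimensions of the non-projective parts need not satisfy a linear recurrence.

The purpose of this article is to remove this obstacle in all ranks and all characteristics. Our main results are Theorems~\ref{thm:main}, \ref{thm:species} and~\ref{thm:gamma} and Corollary~\ref{cor:summands}, in which we prove the following.
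\begin{enumerate}[\,\,(1)]
\item For fixed $p$ and $d$, and for partitions $\lambda$ of $n$ with at most $d$ parts, $\dim T(\lambda)\leq e^{o(n)}$. The same bound holds for the entire minimal tilting complex of the corresponding simple module.
\item For any group and any finite-dimensional module $M$ over $k$, all indecomposable summands of $M^{\otimes n}$ have dimension at most $e^{o(n)}$. Specht modules for partitions of $n$ with at most $d$ parts have at most $e^{o(n)}$ composition factors.
\item For every finite group $G$ the algebra $\hat a(kG)$ is symmetric. The value of a dimension-bounded species at $M$ is a sum of $\dim M$ complex numbers of modulus one.
\item For every tensor ideal $\fX$ the number $\gamma_\fX(M)$ is algebraic, and $\gamma_\fX(M\otimes M^*)=\gamma_\fX(M)^2$. If $\gamma_\fX(M)<2$, then $\gamma_\fX(M)=2\cos(\pi/q)$ for an integer $q\geq2$.
\end{enumerate}
By (1), the exponential growth predicted in \cite{LW} does not occur for any fixed prime. For the ideal of projective modules, the last two assertions of (4) are \cite[Conjecture~1.4]{BS} and a conjecture from the preface of \cite{Ben}. Our bounds depend on $p$ and $d$, and we do not make the term $o(n)$ explicit.

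We prove (1) by induction on $d$, without computing any tilting character. Near a weight far from the origin, the category of $\GL_d$-modules degenerates to one in which the unipotent radicals of two opposite maximal parabolic subgroups commute. Tilting modules are rigid, so it suffices to bound them in this degeneration. This is a problem about modules over a divided power algebra $A$, equivariant for a Levi subgroup. The key step is to replace $A$ by an $E_\infty$-algebra which has a left resolution by tilting modules of the Levi subgroup. The cells which must be attached are controlled by the topological Andr\'e--Quillen homology of $A$, which is very small. This step is close in spirit to the theorem of Selick and Wu \cite{SW} that the minimal functorial coalgebra retract of a tensor algebra has primitive elements only in $p$-power degrees. Controlling cells by Quillen homology is a standard technique in topology, see e.g. \cite{GKR}, and our truncations of tilting complexes are weight truncations in the sense of \cite{Bon}. The passage from (1) to (3) uses Adams operations, as introduced for Green rings in \cite{BenPsi}.

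Section~\ref{sec:prelim} contains notation and background material. In Section~\ref{sec:parabolic} we treat modules over a maximal parabolic subgroup, and in Section~\ref{sec:local} we carry out the degeneration. The induction is completed in Section~\ref{sec:global}. Finally, Section~\ref{sec:species} is devoted to species.

\section{Notation and background results}\label{sec:prelim}

\subsection{General notation}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and modules are finite-dimensional unless otherwise stated. Complexes are graded cohomologically. If $C$ is a bounded complex, then $\dim C$ is the sum of the dimensions of its terms. We write $\sigma_{\geq a}C\to C\to\sigma_{<a}C$ for the brutal truncations, and $\tau$ for the canonical ones.

A non-negative function $f$ is \emph{subexponential} if $\limsup_n f(n)^{1/n}\leq1$. This class is closed under sums, products, linear changes of the variable and passage to $n\mapsto\max_{j\leq n}f(j)$. All constants and subexponential functions may depend on $p$ and $d$.

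\subsection{Minimal tilting complexes}
Let $\cC$ be the module category of a split quasi-hereditary algebra with poset $\pi$. We denote its simple, standard and costandard modules by $L(\mu)$, $\Delta(\mu)$ and $\nabla(\mu)$. A module is \emph{tilting} if it has both a $\Delta$-filtration and a $\nabla$-filtration.

For a convex subset $\Sigma\subseteq\pi$, the Serre subquotient $\cC[\Sigma]$ is again a category of this kind. If $\pi'$ is an ideal of $\pi$, then the inclusion of $\cC[\pi']$ and the quotient functor to $\cC[\pi\setminus\pi']$ preserve $\Delta$- and $\nabla$-filtrations. They give a recollement of bounded derived categories. The left adjoint $j_!$ of the quotient functor preserves standard modules, and the right adjoint $j_*$ preserves costandard modules. We refer to \cite{CPS,Rin,Gru} for these facts and for the next proposition.

\begin{prop}\label{prop:omnibus}{\ }
\begin{enumerate}[\,\,\rm(a)]
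\item The bounded homotopy category of tilting modules is equivalent to $D^b(\cC)$. Every object $X$ is represented by a \emph{minimal} tilting complex $C(X)$, that is, one whose differentials lie in the radical. It is a direct summand of every bounded tilting complex representing $X$. For a triangle $X'\to X\to X''$, the term $C(X)^i$ is a summand of $C(X')^i\oplus C(X'')^i$.
\item Let $D^{\leq a}$, resp. $D^{\geq a}$, consist of the objects $X$ for which $C(X)$ lies in degrees $\leq a$, resp. $\geq a$. Then $\Hom(D^{\geq a+1},D^{\leq a})=0$, $\Delta(\mu)\in D^{\geq0}$ and $\nabla(\mu)\in D^{\leq0}$.
\item A module $M$ has a $\nabla$-filtration if and only if $\Ext^1(\Delta(\mu),M)=0$ for all $\mu$, and dually.
\item If all chains in $\pi$ have length at most $h$, then every module lies in $D^{\geq-h}\cap D^{\leq h}$. In particular, tilting modules have projective dimension at most $h$.
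\item Every $X\in D^b(\cC)$ is an iterated extension of
\[\delta(X):=\sum_{\mu,i}\dim\Hom(X,\nabla(\mu)[i])\]
shifts of standard modules.
\end{enumerate}
\end{prop}

Part (d) follows by induction from the maps $\Delta(\mu)\twoheadrightarrow L(\mu)\hookrightarrow\nabla(\mu)$. Part (e) holds because the standard and the costandard modules form dual exceptional sequences.

We let $\|X\|$ be the total number of standard factors in the terms of $C(X)$, and we set $g(\cC):=\max_\mu\|\Delta(\mu)\|$. Both $\delta$ and $\|\cdot\|$ are subadditive on triangles, and $\|X\|\leq\delta(X)g(\cC)$.

\begin{lem}\label{lem:glue}
Assume that $\Delta(\mu)$ and $\nabla(\mu)$ have the same composition factors for every $\mu$, and set $\kappa:=\max_\mu\delta(\nabla(\mu))$. If $\pi'$ is a non-empty proper ideal of $\pi$, then
\[g(\cC)\leq5\kappa\, g(\cC[\pi'])\,g(\cC[\pi\setminus\pi']).\]
\end{lem}

\begin{proof}
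Set $g':=g(\cC[\pi'])$. For $\mu\in\pi'$ we have $\|\Delta(\mu)\|\leq g'$. The other standard modules are images under $j_!$ of standard modules of the quotient. Hence it suffices to prove that $\|j_!\overline T\|\leq5\kappa g't$ whenever $\overline T$ is a tilting module of the quotient with $t$ standard factors.

The cone $Z$ of $j_!\overline T\to j_*\overline T$ lies in $D^b(\cC[\pi'])$. As $j_!\overline T$ has $t$ standard factors and $j_*\overline T$ has $t$ costandard factors, $\|Z\|\leq(1+\kappa)tg'$. Let $T$ be the fibre of $j_*\overline T\to\sigma_{<0}C(Z)$. There are triangles
\[j_!\overline T\to T\to\sigma_{\geq0}C(Z)\qquad\text{and}\qquad(\sigma_{<0}C(Z))[-1]\to T\to j_*\overline T.\]
Thus $T\in D^{\geq0}\cap D^{\leq0}$ is a tilting module, and $\|T\|=\delta(T)\leq t+\|Z\|$. The first triangle gives $\|j_!\overline T\|\leq t+2\|Z\|\leq5\kappa g't$.
\end{proof}

\subsection{The general linear group and its parabolic subgroups}
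Our reference is \cite{Jan}, in particular Chapters II.A and II.E. Let $\bG:=\GL_d(k)$, with natural module $V$, weight lattice $\IZ^d$ and simple roots $\alpha_1,\dots,\alpha_{d-1}$. The symbol $\leq$ denotes the dominance order of $\bG$. We set
\[|\lambda|:=\max_r|\lambda_r|,\qquad\hgt\lambda:=\sum_{r=1}^{d-1}\tfrac{r(d-r)}2(\lambda_r-\lambda_{r+1}),\]
so that $\hgt\alpha_r=1$. For a finite saturated set $\pi$ of dominant weights, the rational modules with composition factors in $\pi$ are the modules over the generalised Schur algebra $S(\pi)$. This is a quasi-hereditary quotient of the distribution algebra $\Dist(\bG)$, and its Ext-groups agree with those of $\bG$. The Weyl modules $\Delta(\lambda)$ have dimension bounded by a polynomial in $|\lambda|$. Tensor products and restriction to Levi subgroups preserve $\Delta$- and $\nabla$-filtrations, and the exterior powers of $V$ are tilting. The analogous facts hold for Levi subgroups.

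We define
\[f_d(n):=\max\{\dim C(L(\lambda))\mid\lambda\text{ dominant},\ |\lambda|\leq n\}.\]
If all weights $\nu$ of the cohomology of a bounded complex $X$ satisfy $|\nu|\leq n$, then $\dim C(X)\leq f_d(n)\dim H^*(X)$.

\begin{lem}\label{lem:ext}
There is a subexponential function $\kappa$ such that $\delta(M)\leq\kappa(n)\dim M$ for every $\bG$-module $M$ whose weights $\nu$ satisfy $|\nu|\leq n$.
\end{lem}

\begin{proof}
Only the weights $\mu$ with $|\mu|\leq n$ contribute to $\delta(M)$. Let $\mathbf B$ be the negative Borel subgroup, with unipotent radical $\bU$. Then $\Ext^*_\bG(M,\nabla(\mu))\cong\Ext^*_{\mathbf B}(M,\mu)$. Filtering $M$ by weights, we see that it suffices to bound the weight spaces of $H^*(\bU,k)$ of height $O(n)$. A central series of $\bU$ bounds these by the weight spaces of a tensor product of copies of $H^*(\mathbb G_a,k)$, one for each positive root. The graded-commutative algebra $H^*(\mathbb G_a,k)$ is generated by at most two classes of each weight $p^s$, $s\geq0$ \cite[I.4.27]{Jan}. So we are counting monomials in $O(\log n)$ variables with exponents $O(n)$. There are $n^{O(\log n)}$ of them.
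\end{proof}

\begin{nota}\label{nota:levi}
For $1\leq c<d$, write $V=V_1\oplus V_2$, where $V_1$ is spanned by the first $c$ basis vectors. Let $\bL:=\GL(V_1)\times\GL(V_2)$, and let $\bP^\pm=\bU^\pm\bL$ be the corresponding upper and lower parabolic subgroups. The groups $\bU^\pm$ are vector groups. Hence $A^\pm:=\Dist(\bU^\pm)=\bigoplus_{j\geq0}A^\pm_j$ are divided power algebras, and in particular they are commutative. We set $A:=A^-$.

Let $\lambda$ be dominant. The \emph{depth} of a weight $\nu\leq\lambda$ is the coefficient of $\alpha_c$ in $\lambda-\nu$. Thus $A^-_j$ raises depth by $j$, and $A^+_j$ lowers it by $j$. If the weights of $M$ are $\leq\lambda$, then $M_j$ denotes its part of depth $j$, and $M_{\leq m}$ is obtained by discarding the parts of depth greater than $m$. We let $\Omega_j(\lambda)$ be the set of $\bL$-dominant weights $\mu\leq\lambda$ of depth $j$, and we set $\Omega(\lambda,m):=\bigcup_{j\leq m}\Omega_j(\lambda)$. These sets are finite and saturated for $\bL$. The weights $\mu\in\Omega(0,m)$ satisfy $|\mu|\leq m$, so chains in $\Omega(0,m)$ have length $O(m)$.
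\end{nota}

\begin{lem}\label{lem:free}
Assume that $\lambda_c-\lambda_{c+1}\geq2m$, and let $\mu\in\Omega_j(\lambda)$ with $j\leq m$. Then $\mu$ is dominant, and the action of $A$ induces an isomorphism $A_{\leq m-j}\otimes\Delta_\bL(\mu)\cong\Delta(\mu)_{\leq m}$.
\end{lem}

\begin{proof}
We have $\mu_c-\mu_{c+1}\geq2m-2j\geq m-j$, so $\mu$ is dominant. The part of $\Delta(\mu)$ of depth $j$ is $\Delta_\bL(\mu)$, and it generates $\Delta(\mu)$ over $A$. By Weyl's character formula, $\ch\Delta(\mu)=\ch A\cdot\sum_w\pm\ch\Delta_\bL(w\cdot\mu)$, where $w$ runs over the minimal coset representatives for the Weyl group of $\bL$. If $w\neq1$, then $w\cdot\mu\leq s_{\alpha_c}\cdot\mu$. The latter weight has depth $j+\mu_c-\mu_{c+1}+1>m$. So the characters of the two modules agree.
\end{proof}

\begin{conv}\label{conv:ind}
In Sections~\ref{sec:parabolic} and~\ref{sec:local} we fix $c$, and we assume that $f_{d'}$ is subexponential for all $d'<d$. Simple $\bL$-modules are outer tensor products. Hence the subexponential function $f_\bL:=f_cf_{d-c}$ bounds minimal tilting complexes for $\bL$ in the way that $f_d$ does for $\bG$.
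\end{conv}

\section{Modules over a maximal parabolic subgroup}\label{sec:parabolic}

In this section depth is measured from $\lambda=0$. Let $\cA_j$ be the category of all rational $\bL$-modules, possibly infinite-dimensional, whose weights are $\leq0$ and of depth $j$. It is the category of all modules over $S_\bL(\Omega_j(0))$. The product $\cA:=\prod_{j\geq0}\cA_j$ is closed under tensor products, and $A$ is a commutative algebra in $\cA$. We let $\cP_m$ be the category of finite-dimensional $A$-modules in $\cA$ which vanish in depth greater than $m$.

\subsection{The highest weight structure}

\begin{lem}\label{lem:P}{\ }
\begin{enumerate}[\,\,\rm(a)]
\item The category $\cP_m$ is a highest weight category with poset $\Omega(0,m)$. Its standard modules are the $(A\otimes\Delta_\bL(\mu))_{\leq m}$. Its costandard modules are the $\nabla_\bL(\mu)$, with $A$ acting through its augmentation. Its tilting modules are tilting as $\bL$-modules.
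\item There is a homomorphism $A\to B$ of commutative algebras in $\cA$ such that $B_0=k$, every $B_j$ is a tilting $\bL$-module, and $B_{\leq m}$ has a $\Delta$-filtration in $\cP_m$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The simple objects are the simple $\bL$-modules. The exact functor $N\mapsto(A\otimes N)_{\leq m}$ is left adjoint to the forgetful functor. It sends projective covers to projective covers, and these inherit the required filtrations. The adjunction passes to Ext-groups, which identifies the costandard modules. By Lemma~\ref{lem:free}, the module $A_j$ is, up to a twist by a character, a summand of the restriction to $\bL$ of a Weyl module. So it has a $\Delta_\bL$-filtration, and hence so does every standard module of $\cP_m$. The last assertion follows.

(b) The $\bP^-$-module $E:=\Lambda^cV\otimes(\det V_1)^{-1}$ is generated over $A$ by $E_0=k$. It is therefore a quotient of the commutative algebra $A$ by an $\bL$-stable ideal. Set $B:=E^{\otimes2m}$. The comultiplication of $A$ gives an algebra homomorphism $A\to B$, and the resulting action of $A$ on $B$ is the usual action on a tensor product. Up to a twist, $B$ is the restriction of the tilting $\bG$-module $(\Lambda^cV)^{\otimes2m}$. Hence it is tilting for $\bL$. Applying Lemma~\ref{lem:free} to the factors of a Weyl filtration shows that $B_{\leq m}$ has a $\Delta$-filtration in $\cP_m$.
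\end{proof}

\subsection{Commutative algebras in the derived category}

\begin{nota}\label{nota:D}
Let $\cD$ be the derived $\infty$-category of $\cA$. Since the tensor product is exact, $\cD$ is a presentably symmetric monoidal stable $\infty$-category; see \cite{Lur} for this language.
\begin{enumerate}[\,\,1.]
\item We let $\cD^{\leq a}$ consist of the objects $X$ such that $\Hom(T,X[i])=0$ for all $i>a$ and all tilting modules $T\in\cA$. By tilting theory, these are the objects represented by complexes of arbitrary direct sums of tilting modules in degrees $\leq a$. Hence $\cD^{\leq a}$ is closed under colimits and extensions, and $\cD^{\leq a}\otimes\cD^{\leq b}\subseteq\cD^{\leq a+b}$. A bounded tilting complex in degrees $>a$ has no non-zero morphism to an object of $\cD^{\leq a}$.
\item An \emph{algebra} is an $E_\infty$-algebra $Y$ in $\cD$ with $Y_0=k$. It is augmented by the projection to depth $0$. If $X_0=0$, then the free algebra on $X$ is $\Sym X=\bigoplus_r\Sym^rX$, where $\Sym^rX$ is the object of \emph{homotopy} orbits of the symmetric group on $X^{\otimes r}$. Thus $\Sym$ preserves $\cD^{\leq0}$. Ordinary symmetric powers do not, and this is why we use $E_\infty$-algebras.
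\item We write $Q(Y)$ for the derived indecomposables of $Y$, that is, its topological Andr\'e--Quillen homology. The functor $Q$ preserves colimits, $Q(\Sym X)=X$, and there are natural maps $Y_j\to Q(Y)_j$ for $j>0$. Both $\Sym$ and $Q$ commute with forgetting the action of $\bL$.
\item An object $X$ of $\cD$, or a complex of vector spaces graded by depth, is \emph{small} if there is a constant $C$ with $H^i(X_j)=0$ for $i>Cj$, and the function $N\mapsto\sum_{j\leq N,\,|i|\leq N}\dim H^i(X_j)$ is finite and subexponential.
\end{enumerate}
\end{nota}

\begin{lem}\label{lem:filt}
Let $Y$ be an algebra. There are filtrations as follows, each of them finite in each depth.
\begin{enumerate}[\,\,\rm(a)]
\item Every $Y$-module $M$ has a filtration with factors $Y\otimes(k\otimes_YM)_r$, $r\geq0$. The fibre of $M_j\to(k\otimes_YM)_j$ has a filtration with factors $Y_{j-r}\otimes(k\otimes_YM)_r$, $r<j$.
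\item The object $Y$ has a filtration whose factors have direct sum $\Sym Q(Y)$. The fibre of $Y_j\to Q(Y)_j$ has a filtration whose factors have direct sum $(\Sym(Q(Y)_{<j}))_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $M$ vanishes in depth less than $r$, then $M_r=(k\otimes_YM)_r$. The cone of $Y\otimes M_r\to M$ then vanishes in depth at most $r$. Now iterate.

(b) We construct algebras $Y^{[j]}\to Y$ which are equivalences in depth at most $j$, starting with $Y^{[0]}=k$. Let $X_j$ be the cone of $Y^{[j-1]}_j\to Y_j$, and set
\[Y^{[j]}:=Y^{[j-1]}\otimes_{\Sym(X_j[-1])}k.\]
Then $Y$ is the colimit of the $Y^{[j]}$. Applying $Q$ gives $Q(Y)_j=X_j$, and the fibre of $Y_j\to Q(Y)_j$ is $Y_j^{[j-1]}$. We have $k\otimes_{\Sym(X_j[-1])}k=\Sym X_j$. So (a), applied to the $\Sym(X_j[-1])$-module $k$, shows that $Y^{[j]}$ has a filtration with factors $Y^{[j-1]}\otimes\Sym^rX_j$. Both claims follow by induction.
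\end{proof}

\begin{lem}\label{lem:small}{\ }
\begin{enumerate}[\,\,\rm(a)]
\item If $Y$ is an algebra and $Q(Y)$ is small, then $Y$ is small.
\item The object $Q(A)$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
We may forget the action of $\bL$.

(a) By Lemma~\ref{lem:filt}(b) it suffices to show that $\Sym X$ is small when $X$ is small and $X_0=0$. Replacing each $X_j$ by $X_j[2Cj]$, for an integer $C$, shifts the homology of $(\Sym X)_j$ in the same way and does not affect smallness. So we may assume that the homology of $X$ lies in positive homological degrees.

By \cite[Theorem~I.4.1]{CLM}, the homology of $\Sym X$ is then the free graded-commutative algebra on certain classes obtained by applying sequences of Dyer--Lashof operations to a homogeneous basis of $H_*(X)$. Each operation multiplies depth by $p$ and does not decrease degree. It is specified by a non-negative integer, which is at most the degree of the resulting class, and by the presence or absence of a Bockstein. Hence a generator of depth and degree at most $N$ arises from a basis element of depth and degree at most $N$ by one of $N^{O(\log N)}$ sequences.

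It follows that the number $a_N$ of generators whose depth and degree add up to $N$ is subexponential. The Hilbert series for this total grading is dominated coefficientwise by $\prod_{N\geq1}(1-z^N)^{-a_N}$. This product converges for $|z|<1$, so its coefficients are subexponential.

(b) The algebra $A$ is a tensor product of algebras $k[x]/(x^p)$, with $\dim\bU^-$ factors for each depth $p^s$ of $x$. The functor $Q$ turns tensor products into direct sums, and only $O(\log N)$ factors contribute in depth at most $N$. Since $k[x]/(x^p)=k[x]\otimes_{k[y]}k$ with $y\mapsto x^p$, each contribution is the cone of a map $Q(k[y])\to Q(k[x])$.

By \cite{RR} and \cite{BM}, the homology of $Q(k[x])$, summed over all depths, is $H_*(H\IZ;k)$, the homology of the integral Eilenberg--Mac\,Lane spectrum. This embeds in the dual Steenrod algebra, with scalars extended to $k$. The latter is a connected graded-commutative algebra with $O(\log N)$ generators in degrees at most $N$. Its dimension in these degrees is therefore $N^{O(\log N)}$.
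\end{proof}

The next lemma is where the induction hypothesis enters.

\begin{lem}\label{lem:trunc}
Let $X\in\cD$ be small. For all $j\geq0$ and $a\in\IZ$ there is a morphism $W\to X_j$ with cone in $\cD^{\leq a-1}$, where $W$ is a bounded tilting complex in $\cA_j$ lying in degrees between $a$ and $O(j)$. Moreover, $\dim W$ is bounded by a subexponential function of $j+|a|$.
\end{lem}

\begin{proof}
Let $h=O(j)$ bound the lengths of chains in $\Omega_j(0)$. By Proposition~\ref{prop:omnibus}(d), the object $X':=\tau_{<a-h}X_j$ lies in $\cD^{\leq a-1}$. The complex $X'':=\tau_{\geq a-h}X_j$ is bounded, and $\dim H^*(X'')$ is subexponential in $j+|a|$. Set $W:=\sigma_{\geq a}C(X'')$. It lies in the stated degrees, and $\dim W\leq f_\bL(j)\dim H^*(X'')$. As $\Hom(W,X'[1])=0$, the map $W\to X''$ lifts to $X_j$. The cone of the lift is an extension of $\sigma_{<a}C(X'')$ by $X'$.
\end{proof}

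\begin{prop}\label{prop:Y}
There is a morphism of algebras $A\to Y$ such that:
\begin{enumerate}[\,\,\rm(a)]
\item $Y\in\cD^{\leq0}$;
\item $Y$ and $k\otimes_Yk$ are small; and
\item every morphism from $A$ to an algebra $B\in\cD^{\leq0}$ factors through $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:small}(b) and~\ref{lem:trunc}, for each $j\geq1$ there is a map $Z_j\to Q(A)_j$ from a bounded tilting complex in degrees $\geq1$, whose cone $X_j$ lies in $\cD^{\leq0}$. Moreover, the object $X=(X_j)_j$ is small.

We construct algebras $A=Y^{(0)}\to Y^{(1)}\to\cdots$ such that $Q(Y^{(j)})_r$ equals $X_r$ for $r\leq j$ and equals $Q(A)_r$ for $r>j$. Suppose that $Y^{(j-1)}$ is given. By Lemma~\ref{lem:filt}(b), the fibre of $Y^{(j-1)}_j\to Q(A)_j$ lies in $\cD^{\leq0}$. Hence $Z_j\to Q(A)_j$ lifts to $Y^{(j-1)}_j$. The algebra
\[Y^{(j)}:=Y^{(j-1)}\otimes_{\Sym Z_j}k\]
has the required indecomposables. Let $Y$ be the colimit.

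We have $Q(Y)=X$, so (a) follows from Lemma~\ref{lem:filt}(b). As $Q(k\otimes_Yk)=X[1]$, part (b) follows from Lemma~\ref{lem:small}(a). In the situation of (c), every map $Z_j\to B$ is null-homotopic. Therefore every morphism $Y^{(j-1)}\to B$ extends to $Y^{(j)}$.
\end{proof}

\subsection{The tilting resolution of the trivial module}

\begin{prop}\label{prop:trivial}
The dimension of the minimal tilting complex of $k$ in $\cP_m$ is a subexponential function of $m$.
\end{prop}

\begin{proof}
Let $C$ be this complex. Since $k$ is costandard, $C$ lies in degrees $[-h,0]$ with $h=O(m)$. For $0\leq a\leq h$ let $\iota\colon C_a:=\sigma_{\geq-a}C\to C$ be the inclusion, and set $C_{-1}:=0$. The space $H^{-a}(C_a)$ is the kernel of the differential on $C^{-a}$, so
\[\dim C^{-a}\leq\dim H^{-a}(C_a)+\dim H^{-a+1}(C_{a-1}).\]
It therefore suffices to bound $H^{-a}(C_a)$ uniformly in $a$. We do this by showing that $C_a$ is a retract of a $Y$-module with few cells.

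\smallskip
\emph{Step 1: the module $F$.} Apply Lemma~\ref{lem:trunc} to $k\otimes_Yk$. For $0\leq j\leq m$ we obtain maps $W_j\to(k\otimes_Yk)_j$ with cones $W_j'\in\cD^{\leq-a-1}$. Here $W_j$ is a tilting complex in degrees between $-a$ and $O(m)$, whose dimension is subexponential in $m$.

We construct $Y$-modules $k=M^{(-1)}\to M^{(0)}\to\dots\to M^{(m)}$ such that $(k\otimes_YM^{(j)})_r$ equals $W'_r$ for $r\leq j$ and equals $(k\otimes_Yk)_r$ for $r>j$. Suppose that $M^{(j-1)}$ is given. By Lemma~\ref{lem:filt}(a) and Proposition~\ref{prop:Y}(a), the fibre of $M_j^{(j-1)}\to(k\otimes_Yk)_j$ lies in $\cD^{\leq-a-1}$. So $W_j$ lifts to $M_j^{(j-1)}$, and we let $M^{(j)}$ be the cone of $Y\otimes W_j\to M^{(j-1)}$.

Set $M:=M^{(m)}$, and let $F$ be the fibre of $k\to M$. By Lemma~\ref{lem:filt}(a) we have $M_{\leq m}\in\cD^{\leq-a-1}$. The module $F$ is an iterated extension of the modules $Y\otimes W_j$. Since $Y$ is small, $\dim H^{-a}(F_{\leq m})$ is bounded by a subexponential function of $m$ which does not depend on $a$.

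\smallskip
\emph{Step 2: the retraction.} Let $B$ be as in Lemma~\ref{lem:P}(b). By Proposition~\ref{prop:Y}(c), the map $A\to B$ factors through $Y$. Hence $F\to k$ factors through $F':=B\otimes_YF$, which is an iterated extension of the modules $B\otimes W_j$.

We now restrict all modules to $A$ and discard all depths greater than $m$. The $A$-modules in $\cD$ which vanish in these depths form the unbounded derived category of the quasi-hereditary algebra underlying $\cP_m$. Indeed, the objects $(A\otimes P)_{\leq m}$, with $P\in\cA$ indecomposable projective, are compact generators and have the same graded morphism spaces in both categories.

The complex $C_a$ is an iterated extension of objects $(A\otimes\Delta_\bL(\mu))_{\leq m}[i]$ with $i\leq a$. By adjunction these have no non-zero morphisms to $M$. So $\iota\colon C_a\to C\cong k$ lifts to a morphism $u\colon C_a\to F$.

Each term of $(B\otimes W_j)_{\leq m}$ has a $\Delta$-filtration in $\cP_m$, because $B_{\leq m}$ has one and the terms of $W_j$ are tilting. Hence $F'$ lies in the subcategory $D^{\geq-a}$ of $D^b(\cP_m)$. The cone of $\iota$ lies in $D^{\leq-a-1}$. So $F'\to k$ lifts along $\iota$ to a morphism $v\colon F'\to C_a$.

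The composite $\varphi\colon C_a\xrightarrow{u}F\to F'\xrightarrow{v}C_a$ satisfies $\iota\varphi=\iota$. Represent $\varphi$ by a chain map. Then $\iota(\varphi-1)$ is null-homotopic. As $C$ is minimal, every component of $\varphi-1$ lies in the radical. Thus $\varphi$ is an isomorphism, and $\dim H^{-a}(C_a)\leq\dim H^{-a}(F_{\leq m})$, as required.
\end{proof}

\section{$\GL_d$ near a weight with a large gap}\label{sec:local}

\begin{nota}\label{nota:local}
In this section we fix integers $1\leq m\leq n$ and a dominant weight $\lambda$ with $|\lambda|\leq n$ and $\lambda_c-\lambda_{c+1}\geq2m$. Depth is measured from $\lambda$. We write $\Omega_j:=\Omega_j(\lambda)$ and $\Omega:=\Omega(\lambda,m)$, and we let $\pi$ be the set of dominant weights $\mu\leq\lambda$. By Lemma~\ref{lem:free}, $\Omega$ is the complement of an ideal of $\pi$.

Let $e\in S(\pi)$ be the sum of the weight idempotents of depth at most $m$, and set $S:=eS(\pi)e$. The category of $S$-modules is the quotient of that of $S(\pi)$ corresponding to $\Omega$. Its standard and costandard modules are $e\Delta(\mu)$ and $e\nabla(\mu)$ for $\mu\in\Omega$. Set $S_j:=S_\bL(\Omega_j)$, with identity element $1_j$. Lemma~\ref{lem:free} gives
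\begin{equation}\label{eq:dim}
\dim S=\sum_{\mu\in\Omega}(\dim e\Delta(\mu))^2=\sum_{j=0}^m(\dim A_{\leq m-j})^2\dim S_j.
\end{equation}
We let $\overline S$ be the algebra generated by $S_\bL(\Omega)=\prod_{j\leq m}S_j$, $A^+$ and $A^-$, subject to the following relations:
\begin{enumerate}[\,\,(R1)]
\item for each sign, $A^\pm$ and the quotient map $\Dist(\bL)\to S_\bL(\Omega)$ define an algebra homomorphism $\Dist(\bP^\pm)\to\overline S$;
\item $xy1_j=yx1_j$ whenever $x\in A^+$, $y\in A^-_b$ and $j+b\leq m$.
\end{enumerate}
Transposition of matrices preserves these relations, so it induces a contravariant duality on $\overline S$-modules. For $\mu\in\Omega$ we let $\overline\Delta(\mu)$ be $(A^-\otimes\Delta_\bL(\mu))_{\leq m}$, with $A^+$ acting through its augmentation. We let $\overline\nabla(\mu)$ be its dual. Finally, we set $R:=k[[t]]$ and $K:=k((t))$.
\end{nota}

\subsection{The degeneration}

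\begin{lem}\label{lem:degen}{\ }
\begin{enumerate}[\,\,\rm(a)]
\item There is an $R$-order $S_R$ in $K\otimes S$ with $S_R/tS_R\cong\overline S$.
\item The algebra $\overline S$ is quasi-hereditary, with standard modules $\overline\Delta(\mu)$ and costandard modules $\overline\nabla(\mu)$.
\item These modules are the reductions modulo $t$ of $S_R$-lattices in $K\otimes e\Delta(\mu)$ and $K\otimes e\nabla(\mu)$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (R1), elements of $A^\pm$ shift the idempotents $1_j$ according to their degree, and a product is zero if it leaves the range $0\leq j\leq m$. Using (R2) to move $A^+$ to the right, we see that multiplication gives a surjection
\begin{equation}\label{eq:PBW}
\bigoplus_{j=0}^mA^-_{\leq m-j}\otimes S_j\otimes A^+_{\leq m-j}\longrightarrow\overline S.
\end{equation}
Hence $\dim\overline S\leq\dim S$ by \eqref{eq:dim}.

The maps $\Dist(\bP^\pm)\to S$ given by $u\mapsto eue$ are algebra homomorphisms, and their common restriction to $\Dist(\bL)$ factors through $S_\bL(\Omega)$. Let $S_R$ be the $R$-subalgebra of $R\otimes S$ generated by $e\Dist(\bP^-)e$ and the spaces $t^aeA^+_ae$, $a\geq0$. As $\Dist(\bG)=A^-\Dist(\bL)A^+$, it spans $K\otimes S$. So it is $R$-free of rank $\dim S$.

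The associated graded algebra of $\Dist(\bG)$ for the order filtration is commutative. Comparing orders and weights in the triangular decomposition, we obtain for $x\in A_a^+$ and $y\in A^-_b$ that
\[xy-yx\in\sum_{r\geq1}A^-_{b-r}\Dist(\bL)A^+_{a-r}.\]
If $j+b\leq m$, it follows that the commutator of $t^aexe$ and $eye$, multiplied on the right by $1_j$, lies in $tS_R$. Thus the generators of $S_R/tS_R$ satisfy (R1) and (R2), and we get a surjection $\overline S\to S_R/tS_R$. By dimensions, this map and \eqref{eq:PBW} are both bijective.

(b) The relations are homogeneous for the total degree in $A^+$ and $A^-$, and the part of $\overline S$ of degree zero is $S_\bL(\Omega)$. So the simple $\overline S$-modules are the simple $\bL$-modules with highest weights in $\Omega$. Order $\Omega$ by declaring weights of smaller depth to be larger, and by using the dominance order within each $\Omega_j$. Then $\overline\Delta(\mu)$ has simple top labelled by $\mu$, and its other composition factors have smaller labels.

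Let $J_j$ be the image of the summands of \eqref{eq:PBW} of index at most $j$. It is a two-sided ideal. As a left module, $J_j/J_{j-1}$ is a direct sum of copies of $(A^-\otimes S_j)_{\leq m}$, with $A^+$ acting through its augmentation. Let $\varepsilon\in S_j$ be a primitive idempotent belonging to $\mu$. The projective module $\overline S\varepsilon$ is filtered by the $J_r\varepsilon$ with $r\leq j$. The top factor is $(A^-\otimes S_j\varepsilon)_{\leq m}$. The other factors have the form $(A^-\otimes P)_{\leq m}$, with $P$ a projective $S_r$-module and $r<j$. Since each $S_r$ is quasi-hereditary, $\overline S\varepsilon$ has a filtration with top factor $\overline\Delta(\mu)$ and other factors $\overline\Delta(\nu)$ with $\nu$ larger than $\mu$. The costandard modules are identified by duality.

(c) Take the lattices $R\otimes e\Delta(\mu)$ and $\bigoplus_{j\leq m}t^{-j}R\otimes\nabla(\mu)_j$. On the first, the generators coming from $A^+_a$ with $a>0$ act as zero modulo $t$, and the action of $\Dist(\bP^-)$ is unchanged. On the second the same holds with the signs exchanged. The claim follows from Lemma~\ref{lem:free} and its dual.
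\end{proof}

\subsection{The tilting coresolution of a Weyl module}

\begin{lem}\label{lem:special}
The dimension of the minimal tilting complex of the $\overline S$-module $\overline\Delta(\lambda)$ is bounded by a subexponential function of $n$.
\end{lem}

\begin{proof}
Let $T^-$ be a tilting module of $\cP_m$. Let $T^+$ be the contravariant dual of another such module, so that $A^+$ acts on $T^+$. Let $T$ be a tilting $S_j$-module for some $j\leq m$. Then
\[(T^-\otimes T^+\otimes T)_{\leq m}\]
is an $\overline S$-module, with $A^-$ acting on the first factor, $A^+$ on the second and $\bL$ diagonally. We claim that it is tilting. Filtering $T^+$ by depth gives factors $(T^-\otimes T^+_r\otimes T)_{\leq m}$, on which $A^+$ acts through its augmentation. The $\bL$-module $T^+_r\otimes T$ is tilting by Lemma~\ref{lem:P}(a), and $T^-$ has a $\Delta$-filtration in $\cP_m$. So these factors have $\overline\Delta$-filtrations. By duality there is also a $\overline\nabla$-filtration.

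Now let $C^-$ be the minimal tilting complex of $k$ in $\cP_m$, and let $C^+$ be its dual. Let $N$ be an $S_j$-module, regarded as an $\overline S$-module through the augmentations of $A^\pm$. Write $C_\bL(N)$ for its minimal tilting complex over $\bL$. Then $(C^-\otimes C^+\otimes C_\bL(N))_{\leq m}$ is a complex of tilting $\overline S$-modules representing $N$. Its dimension is at most $(\dim C^-)^2f_\bL(n)\dim N$.

The depth filtration of $\overline\Delta(\lambda)$ has factors $N$ of this kind. Hence
\[\dim C(\overline\Delta(\lambda))\leq(\dim C^-)^2f_\bL(n)\dim\Delta(\lambda),\]
and we conclude by Proposition~\ref{prop:trivial}.
\end{proof}

\begin{prop}\label{prop:local}
There is a subexponential function $h$, independent of $\lambda$ and $m$, such that the $S$-module $e\Delta(\lambda)$ satisfies $\|e\Delta(\lambda)\|\leq h(n)$.
\end{prop}

\begin{proof}
We use two facts about $S_R$-lattices, writing a bar for reduction modulo $t$. First, an $\overline S$-module $X$ with $\Ext^2_{\overline S}(X,X)=0$ is the reduction of a lattice \cite[Proposition~1.6]{ADS}. Secondly, let $M$ and $N$ be lattices with $\Ext^1_{\overline S}(\overline M,\overline N)=0$. Then $\Ext^1_{S_R}(M,N)=0$ by Nakayama's lemma, and so every homomorphism $\overline M\to\overline N$ lifts.

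By Proposition~\ref{prop:omnibus}(b), the complex of Lemma~\ref{lem:special} is a coresolution
\[0\to\overline\Delta(\lambda)\to\overline T^0\to\dots\to\overline T^r\to0.\]
Lift each $\overline T^i$ to a lattice $T^i$. By the second fact, Lemma~\ref{lem:degen}(c) and Proposition~\ref{prop:omnibus}(c), the module $K\otimes_RT^i$ is tilting for $K\otimes S$.

Let $M$ be the lattice lifting $\overline\Delta(\lambda)$ from Lemma~\ref{lem:degen}(c). The injection $\overline M\to\overline T^0$ lifts to a map $M\to T^0$. This map is injective and its cokernel $M'$ is a lattice. The module $\overline{M'}$ is coresolved by $\overline T^1\to\dots\to\overline T^r$, so $\Ext^1_{\overline S}(\overline{M'},\overline T^1)=0$. We may thus repeat the argument and lift the whole coresolution.

Extending scalars to $K$ gives a tilting coresolution of $K\otimes e\Delta(\lambda)$ of dimension $\dim C(\overline\Delta(\lambda))$. As $k$ is algebraically closed, minimal complexes remain minimal after extending scalars to $K$. Therefore $\|e\Delta(\lambda)\|\leq\dim C(e\Delta(\lambda))\leq\dim C(\overline\Delta(\lambda))$.
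\end{proof}

\section{$\GL_d$ at arbitrary weights}\label{sec:global}

\begin{thm}\label{thm:main}
Let $p$ be a prime and let $d\geq1$.
\begin{enumerate}[\,\,\rm(a)]
\item The function $f_d$ is subexponential. Thus every $\GL_d$-module $M$ whose weights $\nu$ satisfy $|\nu|\leq n$ is quasi-isomorphic to a bounded complex of tilting modules of total dimension at most $e^{o(n)}\dim M$.
\item The function $n\mapsto\max\{\dim T(\lambda)\mid|\lambda|\leq n\}$ is subexponential.
\end{enumerate}
\end{thm}

\begin{proof}
(a) We have $f_1=1$. So let $d\geq2$, and assume that Convention~\ref{conv:ind} holds. We choose $h$ in Proposition~\ref{prop:local} to be valid for all $c$. For real $x\geq0$ set
\[g(x):=\max\{\|\Delta(\lambda)\|\mid\lambda\text{ dominant},\ \hgt\lambda\leq x\}.\]
This is finite, since twisting by the determinant changes neither $\hgt\lambda$ nor $\|\Delta(\lambda)\|$.

Let $n\geq4d^3$ and set $m:=\lceil n/(4d^3)\rceil$, so that $d^3m\leq n/2$. Let $\lambda$ be dominant with $\hgt\lambda\leq n$. After twisting we may assume that $\lambda_d=0$, and then $|\lambda|\leq2n$. Let $\pi$ be the set of dominant weights $\mu\leq\lambda$, and let $\cC$ be the category of $S(\pi)$-modules. Consider the ideals
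\[\pi_r:=\{\mu\in\pi\mid\hgt\mu\leq n/2+rm\}\qquad(0\leq r\leq2d^3).\]
The first contains the minimal element of $\pi$, and the last is $\pi$.

Let $\Sigma:=\pi_{r+1}\setminus\pi_r$ and $\mu\in\Sigma$. As $\hgt\mu>d^3m$, there is an index $c$ with $\mu_c-\mu_{c+1}\geq2m$. Every $\nu\in\Sigma$ with $\nu\leq\mu$ satisfies $\hgt(\mu-\nu)<m$. Hence the set of these $\nu$ is an ideal of $\Sigma$, and it is the complement of an ideal of $\Omega(\mu,m)$. The number $\|\Delta(\mu)\|$ is unchanged on passing to an ideal containing $\mu$, and it does not increase on passing to a quotient. So Proposition~\ref{prop:local} gives $g(\cC[\Sigma])\leq h(2n)$.

We now apply Lemma~\ref{lem:glue} at most $2d^3$ times. The constant $\kappa$ in that lemma is subexponential in $n$ by Lemma~\ref{lem:ext}. We obtain a subexponential function $h'$ with
\[g(n)\leq h'(n)\,g(n/2)\qquad\text{for all }n\geq4d^3.\]
Given $\epsilon>0$, we have $\log h'(n)\leq\epsilon n+O(1)$. Iterating yields $\log g(n)\leq2\epsilon n+O(\log n)$. Thus $g$ is subexponential.

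Finally, if $|\lambda|\leq n$, then $\|L(\lambda)\|\leq\kappa(n)\dim L(\lambda)\,g(d^3n)$ by Lemma~\ref{lem:ext}. Since Weyl modules have polynomially bounded dimension, $f_d$ is subexponential.

(b) Comparing characters shows that $T(\lambda)$ is a summand of a term of $C(L(\lambda))$.
\end{proof}

\begin{cor}\label{cor:summands}
For all $p$ and $d$ there is a subexponential function $F$ with the following properties.
\begin{enumerate}[\,\,\rm(a)]
\item Let $G$ be any group and let $M$ be a $kG$-module of dimension $d$. Then the dimensions of the pairwise non-isomorphic indecomposable summands of $M^{\otimes n}$ add up to at most $F(n)$.
\item If $\mu$ is a partition of $n$ with at most $d$ parts, then the Specht module $S^\mu$ over $k$ has at most $F(n)$ composition factors, counted with multiplicity.
\end{enumerate}
\end{cor}

\begin{proof}
Let $F(n)$ be the sum of the numbers $\dim T(\lambda)$ over the partitions $\lambda$ of $n$ with at most $d$ parts. There are at most $(n+1)^d$ terms, so $F$ is subexponential. The module $V^{\otimes n}$ is a direct sum of copies of these $T(\lambda)$. Restricting along $G\to\GL(M)$ gives (a).

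For (b), every composition factor $D^\lambda$ of $S^\mu$ has $\lambda\geq\mu$, so $\lambda$ has at most $d$ parts. Its multiplicity equals the multiplicity of $\nabla(\mu)$ in $T(\lambda)$ \cite{Don,Erd}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main}(b) extends to every simply connected semisimple group over $k$. Indeed, let $M$ be the direct sum of the fundamental tilting modules. Then $T(\lambda)$ is an indecomposable summand of $M^{\otimes n}$, where $n$ is the sum of the coefficients of $\lambda$ in the fundamental weights. So Corollary~\ref{cor:summands}(a) applies.
\end{rem}

\section{Species of the Green ring}\label{sec:species}

Throughout this section $G$ is a finite group and $M$ is a $kG$-module of dimension $d\geq1$. For a tilting module $T$ of $\GL_d\cong\GL(M)$ we write $T(M)$ for its restriction to $G$. We regard $\ch T$ as a symmetric Laurent polynomial on $(\IC^\times)^d$, and we let $\mathbb T\subseteq(\IC^\times)^d$ be the compact torus.

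Let $\ell\neq p$ be a prime. The cyclic permutation of the factors acts semisimply on $T^{\otimes\ell}$. Let $T_+$ be its fixed space, and let $T_-$ be its eigenspace for a primitive $\ell$-th root of unity. Both are tilting modules, and $T_+\oplus T_-$ is a summand of $T^{\otimes\ell}$. Counting orbits on a basis of tensor products of weight vectors gives
\begin{equation}\label{eq:adams}
\ch T(z^\ell)=\ch T_+(z)-\ch T_-(z).
\end{equation}

\subsection{Dimension-bounded species}

\begin{thm}\label{thm:species}
Let $s$ be a dimension-bounded species of $a(kG)$.
\begin{enumerate}[\,\,\rm(a)]
\item There is $z=(z_1,\dots,z_d)\in\mathbb T$ such that $s(T(M))=\ch T(z)$ for all tilting modules $T$. In particular $s(M)=z_1+\dots+z_d$, and $s(\Lambda^rM)$ is the $r$-th elementary symmetric function of $z$.
\item We have $s(M^*)=\overline{s(M)}$. Hence the Banach $*$-algebra $\hat a(kG)$ is symmetric.
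\end{enumerate}
\end{thm}

\begin{proof}
Characters identify the split Grothendieck ring of tilting modules with the ring of symmetric Laurent polynomials. So the ring homomorphism $T\mapsto s(T(M))$ is evaluation at a point $z\in(\IC^\times)^d$. This point lies in the set
\[Z:=\{w\in(\IC^\times)^d\mid|\ch T(w)|\leq\dim T\text{ for all tilting modules }T\}.\]
The exterior powers of $V$ and of $V^*$ show that the coordinates of the points of $Z$, and their inverses, are uniformly bounded.

We claim that $w^\ell\in Z$ whenever $w\in Z$. By \eqref{eq:adams} we have $|\ch T'(w^\ell)|\leq(\dim T')^\ell$ for every tilting module $T'$. Fix a tilting module $T$, and write $T^{\otimes n}=\bigoplus_rT_r$ with each $T_r$ indecomposable. By Theorem~\ref{thm:main}(b), $D(n):=\max_r\dim T_r$ is subexponential. Now
\[|\ch T(w^\ell)|^n\leq\sum_r(\dim T_r)^\ell\leq D(n)^{\ell-1}(\dim T)^n.\]
Taking $n$-th roots and letting $n$ tend to infinity proves the claim.

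Thus the powers $z_i^{\pm\ell^r}$ remain bounded as $r$ grows, so $z\in\mathbb T$. This proves (a). Part (b) follows, since $s(M^*)=\ch V^*(z)=\sum_iz_i^{-1}$.
\end{proof}

\begin{rem}
The boundedness assumption is necessary. For the Klein four-group in characteristic $2$ there is a species which sends $\Omega^n(k)$ to $2^n$ for all $n\in\IZ$, and which vanishes on the indecomposable modules of even dimension.
\end{rem}

\subsection{Growth rates modulo tensor ideals}

Let $\fX$ be a representation ideal in the sense of \cite{Ben}. This is a set of isomorphism classes of indecomposable modules, not containing $k$, which is closed under duals and under taking indecomposable summands of tensor products with arbitrary modules. We write $\core_\fX(N)$ for the module obtained from $N$ by deleting its summands in $\fX$, and we set
\[\gamma_\fX(M):=\lim_{n\to\infty}\big(\dim\core_\fX(M^{\otimes n})\big)^{1/n}.\]
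The invariant $\gamma(M)$ of \cite{BS} is the case in which $\fX$ consists of the projective indecomposable modules. A species $s$ is \emph{$\fX$-core bounded} if $|s(N)|\leq\dim\core_\fX(N)$ for all $N$. By Gelfand's spectral radius formula, $\gamma_\fX(M)$ is the supremum of $|s(M)|$ over these species; see the preface of \cite{Ben}.

\begin{thm}\label{thm:gamma}
Let $b_n$ be the number of indecomposable summands of $\core_\fX(M^{\otimes n})$, counted with multiplicity. Let $Z_\fX\subseteq\mathbb T$ be the set of common zeros of the characters of the tilting modules $T$ with $\core_\fX(T(M))=0$. Then:
\begin{enumerate}[\,\,\rm(a)]
\item $\gamma_\fX(M\otimes M^*)=\gamma_\fX(M)^2$;
\item $\gamma_\fX(M)=\lim_nb_n^{1/n}=\max_{z\in Z_\fX}|z_1+\dots+z_d|$, and this number is algebraic;
\item if $\core_\fX(M\otimes M^*)\cong k$, then $\gamma_\fX(M)=1$; and
\item if $\gamma_\fX(M)<2$, then $\gamma_\fX(M)=2\cos(\pi/q)$ for an integer $q\geq2$.
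\end{enumerate}
\end{thm}

\begin{proof}
Write $\gamma:=\gamma_\fX(M)$ and $\chi(z):=z_1+\dots+z_d$.

(a) Every $\fX$-core bounded species is dimension-bounded. So it satisfies $s(M\otimes M^*)=|s(M)|^2$ by Theorem~\ref{thm:species}(b).

(b) If $s$ is $\fX$-core bounded, then the point $z$ of Theorem~\ref{thm:species}(a) lies in the compact set $Z_\fX$. Hence $\gamma\leq\max_{Z_\fX}|\chi|$. Conversely, let $z\in Z_\fX$. At most $b_n$ indecomposable summands $T$ of $V^{\otimes n}$, counted with multiplicity, have $\core_\fX(T(M))\neq0$. The characters of the others vanish at $z$. So $|\chi(z)|^n\leq b_nF(n)$, with $F$ as in Corollary~\ref{cor:summands}. Thus
\[|\chi(z)|\leq\liminf b_n^{1/n}\leq\limsup b_n^{1/n}\leq\gamma,\]
which proves the equalities. The set $Z_\fX\subseteq\mathbb R^{2d}$ and the function $|\chi|^2$ are defined by polynomials with rational coefficients. The maximum is therefore algebraic, by the Tarski--Seidenberg theorem.

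(c) Any module $N$ is a summand of $N\otimes N^*\otimes N$. So $\core_\fX(N)\neq0$ implies $\core_\fX(N\otimes N^*)\neq0$. Since $M^{\otimes n}\otimes(M^{\otimes n})^*$ has $\fX$-core $k$, it follows that $b_n=1$ for all $n$. Now apply (b).

(d) By \eqref{eq:adams}, the set $Z_\fX$ is stable under $z\mapsto z^r$ for all positive integers $r$ prime to $p$. Let $z\in Z_\fX$. The closure of $\{z^r\mid r>0,\ r\equiv1\bmod p\}$ is a coset of an open subgroup of the closed subgroup of $\mathbb T$ generated by $z$. Points of finite order are dense in this coset. Hence they are dense in $Z_\fX$.

Let $z\in Z_\fX$ have finite order. Its Galois conjugates lie in $Z_\fX$. So $|\chi(z)|^2-2$ is an algebraic integer all of whose conjugates lie in $[-2,\gamma^2-2]\subseteq[-2,2)$. By Kronecker's theorem its largest conjugate is $2\cos(2\pi/q)$ for some $q\geq2$. Thus the maximum of $|\chi|$ on the Galois orbit of $z$ is $2\cos(\pi/q)$. By density, $\gamma$ is a supremum of numbers of this form. As $\gamma<2$, only finitely many values of $q$ occur, and the supremum is attained.
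\end{proof}

\begin{rem}
Part (c) applies in particular to the relative endotrivial modules of \cite{Las}. For empty $\fX$, part (b) recovers the theorem of \cite{COT} for finite groups. Our argument does not show that $\gamma_\fX(M)$ is an algebraic \emph{integer} when it exceeds $2$.
\end{rem}

\end{document}
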